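\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Frob}{Frob}

\title{Brauer groups of surfaces in $\bP^3$ over large finite fields}
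\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Brauer groups of smooth surfaces of degree $d$ in $\bP^3$ over $\F_q$ follow Delaunay's distribution as $q$ and then $d$ tend to infinity, at every prime including the characteristic. The main step is an analogue of Igusa's monodromy theorem for the slope one cohomology of ordinary surfaces.
\end{abstract}

\maketitle

\section{Introduction}

The Brauer group of a surface over a finite field of characteristic $p$ plays the role of a Tate--Shafarevich group, and one can ask how it is distributed in a family. When the field is large, this is a question about monodromy. The prime-to-$p$ part is governed by a local system which can be studied over $\C$. The $p$-primary part is governed by a smaller local system, which lives only on the ordinary locus in characteristic $p$. We show that its monodromy is big for surfaces in $\bP^3$, and so find the distribution at all primes.

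Fix a prime $p$ and a degree $d\geq4$. Throughout, $q$ is a power of $p$, and $\ell$ is any prime, possibly equal to $p$. Let $X\subset\bP^3_{\F_q}$ be a smooth surface of degree $d$, with hyperplane class $h$. The group $\Pic(X)/\Z h$ is free \cite[XI]{SGA7}, say of rank $\rho(X)-1$, and
$$\Br(X)[\ell^\infty]\simeq(\Q_\ell/\Z_\ell)^{c_\ell}\oplus T_\ell(X)$$
with $T_\ell(X)$ finite. Put $r_\ell(X):=\rho(X)-1+c_\ell$. The Tate conjecture for $X$ is equivalent to $c_\ell=0$ for one $\ell$, and to the finiteness of $\Br(X)$ \cite{Mil}. We do not assume it.

A finite abelian $\ell$-group $G$ is {\it symplectic} if it carries a nondegenerate alternating pairing, or equivalently if $G\simeq B\oplus B$ for some $B$. Let ${\rm Sp}(G)$ be the group of automorphisms preserving such a pairing. Delaunay's distributions \cite{Del,BKLPR} on symplectic $\ell$-groups are
$$D_{\ell,r}(G):=\frac{|G|^{1-r}}{|{\rm Sp}(G)|}\prod_{i>r}(1-\ell^{1-2i}).$$
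They were proposed as a model for Tate--Shafarevich groups of elliptic curves of rank $r$.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a nonempty finite set of primes, let $r\in\{0,1\}$, and let $G_\ell$ be a symplectic $\ell$-group for each $\ell\in\Sigma$. Let $P_{d,q}$ be the proportion of smooth surfaces $X\subset\bP^3_{\F_q}$ of degree $d$ with $r_\ell(X)=r$ and $T_\ell(X)\simeq G_\ell$ for all $\ell\in\Sigma$. Then
$$\lim_{d\to\infty}\ \limsup_{q\to\infty}\ \Big|P_{d,q}-\frac12\prod_{\ell\in\Sigma}D_{\ell,r}(G_\ell)\Big|=0.$$
\end{theorem}

\begin{remark}
The limiting probabilities add up to $1$. The half with $r=0$ consists of surfaces with $\Pic(X)=\Z h$ and finite Brauer group. Among these, the limiting proportion with $\Br(X)[p]=0$ is $\prod_{i\geq1}(1-p^{1-2i})$, about $42\%$ for $p=2$. For the half with $r=1$, the theorem describes $\Br(X)$ modulo its divisible part, which we do not prove to be zero.
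\end{remark}

Let $\bA$ be the affine space over $\Z$ of quaternary forms of degree $d$, and let $\Delta\subset\bA$ be the discriminant locus. A possibly singular surface in characteristic $p$ is called {\it ordinary} here if Frobenius is bijective on $H^2(X,\cO_X)$ over an algebraic closure. This space has dimension $p_g=\binom{d-1}{3}$. The ordinary surfaces form the open set $\bA^o\subset\bA_{\F_p}$ where the Hasse--Witt determinant is invertible. Put $U^o:=\bA^o\setminus\Delta$.

For every $\ell$, the flat cohomology groups $H^2(\overline X,\Z_\ell(1))$ form a lisse sheaf $\cL_\ell$ on $U^o$, with a perfect symmetric pairing and a section $h$. For $\ell=p$ we construct it in Section \ref{sec:slope}. It is the slope one part of the cohomology, and its rank is $h^{1,1}=b_2-2p_g$. Let $L_\ell$ be a geometric stalk of $\cL_\ell$, let $\Lambda_\ell:=h^\perp\subset L_\ell$, and let
$$\mathcal G\subset\prod_\ell O(L_\ell)$$
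be the image of the geometric fundamental group of $U^o$.

Let $\Lambda$ be an even $\Z_\ell$-lattice, meaning that $Q(x):=\frac12(x,x)$ takes values in $\Z_\ell$. Call $e\in\Lambda$ {\it unimodular} if $(e,\Lambda)=\Z_\ell$. For $e$ isotropic and $w\in e^\perp$, the {\it Eichler transvection} is the isometry
$$E(e,w)\colon x\mapsto x+(x,e)w-(x,w)e-Q(w)(x,e)e.$$
Let $E(\Lambda)$ be the closed group generated by those with $e$ unimodular. The lattice $\Lambda_\ell$ is even, and $E(\Lambda_\ell)$ acts on $L_\ell$ by the same formula.

\begin{theorem}\label{thm:mono}
For every $p$ and every $d\geq4$, the group $\mathcal G$ contains $\prod_\ell E(\Lambda_\ell)$. It also contains an element which is a reflection in every factor.
\end{theorem}

This has consequences in each fixed degree. Define
\begin{equation}\label{eq:sel}
\Sel_n(X):=H^2_{\rm fl}(X,\mu_n)/\langle h\rangle\simeq(\Z/n)^{\rho(X)-1}\oplus\Br(X)[n].
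\end{equation}
The isomorphism comes from the Kummer sequence, which splits because free $\Z/n$-modules are injective.

\begin{corollary}\label{cor:avg}
For $d\geq4$ and $n\geq1$, the average of $|\Sel_n(X)|$ over the smooth ordinary surfaces of degree $d$ over $\F_q$ is $\sum_{m\mid n}m+O(q^{-1/2})$.
\end{corollary}

To prove Theorem \ref{thm:mono} at $p$, we work near one degenerate surface, a union of $d$ planes. It is ordinary, so on a mixed characteristic neighborhood of it we can write $\cL_p$ as a subquotient $W^\perp/W$ of the $p$-adic cohomology of the generic fiber. A connectedness argument shows that the local monodromy in characteristic $p$ contains the local topological monodromy of a complex lift. The local vanishing cycles do not span the primitive cohomology. They do span exactly the primitive part of $W^\perp$, and this is enough.

To deduce Theorem \ref{thm:main}, we apply the Chebotarev density theorem and compute the moments of the fixed module of a random isometry.

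\subsection*{History of the result}
Poonen--Rains \cite{PR} and Bhargava--Kane--Lenstra--Poonen--Rains \cite{BKLPR} extended Delaunay's heuristics to Selmer groups over any global field. Over $\F_q(t)$ these are predictions about Brauer groups of elliptic surfaces. Feng, Landesman and Rains \cite{FLR} proved them for $n$-Selmer groups with $\gcd(q,2n)=1$, taking limits in the same order as we do. For elliptic surfaces at the characteristic, de Jong \cite{dJ} and Achenjang \cite{Ach} bounded the first moment for $n=3$ and $n=2$, by means of explicit parametrizations.

For surfaces in $\bP^3$, Beauville \cite{Bea} computed the topological monodromy group, using Ebeling's work on vanishing lattices \cite{Eb}. With the methods of \cite{FLR}, this is essentially enough to treat primes $\ell\nmid pd$ when $p$ is odd. The main new case of Theorem \ref{thm:main} is $\ell=p$.

Igusa \cite{Ig} determined the $p$-adic monodromy of ordinary elliptic curves. Ekedahl \cite{Ek} and Faltings--Chai \cite{FC} extended this to curves and abelian varieties, and van Hoften--Xiao \cite{vHX} treated Igusa varieties of Hodge type, a setting which is close to our case $d=4$. Bhatnagar \cite{Bha} studied the local $p$-adic monodromy of degenerating ordinary K3 surfaces. For a general family, D'Addezio's parabolicity theorem \cite{DA} describes the Zariski closure of the monodromy, but this does not control its image modulo $p$. We know of no published integral result on the slope one part for a family of surfaces of general type. The analogue of Theorem \ref{thm:main} with $q$ fixed is not addressed here.

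\section{Degeneration to a union of planes}\label{sec:planes}

In this section we work over $\C$. Let $X_0=\{f_0=0\}$ be a union of $d$ planes, no four through a point. Let $\mathbb B\subset\bA(\C)$ be a small ball around $f_0$. Fix a smooth surface $X$ in $\mathbb B\setminus\Delta$, and put $H:=H^2(X,\Z)=H_2(X,\Z)$. A {\it root} is a vector $\delta$ with $(\delta,\delta)=-2$. Its reflection is $s_\delta(x)=x+(x,\delta)\delta$.

\begin{definition}
The {\it local monodromy group} $\Gamma\subset O(H)$ is the image of $\pi_1(\mathbb B\setminus\Delta)$. The set $R\subset H$ of {\it local vanishing cycles} consists of the roots which vanish along a path in $\mathbb B\setminus\Delta$ ending at a surface with one node.
\end{definition}

Let $T_{3,3,4}$ be the tree obtained from the affine diagram $\widetilde E_6$ by joining a new vertex to one of its three ends.

\begin{proposition}\label{prop:top}
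The following hold.
\begin{enumerate}
\item $\Gamma$ is generated by the reflections in $R$, and $R$ is a single $\Gamma$-orbit.
\item $H_2(X_0,\Z)$ is free of rank $p_g+1$. The specialization map $H\to H_2(X_0,\Z)$ is onto, and its kernel is spanned by elements of $R$.
\item $R$ contains eight roots with diagram $T_{3,3,4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Since $\mathbb B$ is simply connected, $\pi_1(\mathbb B\setminus\Delta)$ is generated by meridians. These act as reflections by the Picard--Lefschetz formula. The variety of pairs $(f,P)$, with $P$ a singular point of $\{f=0\}$, is a vector bundle over $\bP^3$ and is proper over $\bA$. Its fiber over $f_0$ is the connected union of the double lines of $X_0$. So the preimage of $\mathbb B$ is a connected manifold, and its image $\Delta\cap\mathbb B$ is irreducible. Hence all meridians are conjugate. Since $s_\delta(\delta)=-\delta$, the set $R$ is one orbit.

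(2) The strata of $X_0$ are projective spaces. In the Mayer--Vietoris spectral sequence, two terms contribute to $H_2(X_0)$, and no differential affects them. One is $H_2$ of the dual complex. This complex is the $2$-skeleton of a simplex with $d$ vertices, so the group is free of rank $\binom{d-1}3$. The other term is $\Z$, generated by a line.

Choose general forms $g,g'$ and a small closed disc $D$, and set
$$Y_\epsilon:=\{f_0+\epsilon g'+tg=0\}\subset\bP^3\times D.$$
We take $X$ to be a fiber over $\partial D$. The threefold $Y_0$ retracts onto $X_0$. Its singularities are ordinary double points, at the intersections of $\{g=0\}$ with the double lines. For $\epsilon\neq0$ much smaller than the radius of $D$, the threefold $Y_\epsilon$ is smooth and $Y_\epsilon\to D$ is a Lefschetz fibration.

Up to homotopy, $Y_0$ is obtained from $Y_\epsilon$ by attaching one $4$-cell for each double point. So $H_2(Y_\epsilon)=H_2(X_0)$. On the other hand, $Y_\epsilon$ is obtained from $X$ by attaching $3$-cells along elements of $R$. This proves (2).

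(3) Choose coordinates so that three of the planes are $x,y,z=0$. For small $\eta\neq0$, the form $f_1=f_0+\eta(x^d+y^d+z^d)$ lies in $\mathbb B$ and has a cusp singularity $T_{d,d,d}$ at $x=y=z=0$. By Gabrielov \cite{Gab}, this singularity has vanishing cycles whose diagram is the tree $T_{d,d,d}$. That tree contains $T_{3,3,4}$, because $d\geq4$. A Lefschetz pencil passing close to $f_1$ gives a Morsification of the singularity, so these cycles belong to $R$.
\end{proof}

\section{Bigness of the monodromy}\label{sec:big}

We use the standard identities
$$E(e,w)E(e,w')=E(e,w+w'),\qquad E(ae,w)=E(e,aw),$$
$$E(e,e)=1,\qquad \gamma E(e,w)\gamma^{-1}=E(\gamma e,\gamma w).$$
If $\delta$ is a root orthogonal to an isotropic vector $e$, a direct computation gives
\begin{equation}\label{eq:tworefl}
s_\delta s_{\delta-e}=E(e,\delta).
\end{equation}

Suppose an even $\Z_\ell$-lattice $\Lambda$ contains roots with diagram $T_{3,3,4}$. Let $e$ be the null root of $\widetilde E_6$, let $\delta_0$ be the extra vertex, and put $f:=e+\delta_0$. Then $U:=\langle e,f\rangle$ is a hyperbolic plane, with $(e,f)=1$, and $s_{\delta_0}$ exchanges $e$ and $f$. The complement $U^\perp$ contains $E_6\otimes\Z_\ell$.

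An even unimodular $\Z_\ell$-lattice of rank at least $3$ contains a hyperbolic plane, and $E_6\otimes\Z_\ell$ has a unimodular summand of rank at least $5$. We fix a second hyperbolic plane $U'=\langle e',f'\rangle\subset E_6\otimes\Z_\ell$.

The next lemma is an $\ell$-adic form of the generation results for vanishing lattices in \cite{Eb}.

\begin{lemma}\label{lem:gen}
Let $\Lambda$ be an even $\Z_\ell$-lattice, and let $G\subset O(\Lambda)$ be the closed group generated by the reflections in a set of roots $R$. Suppose that $R$ is a single $G$-orbit, spans $\Lambda$, and contains a diagram $T_{3,3,4}$. Then $G\supset E(\Lambda)$. Moreover, every unimodular isotropic vector is $E(\Lambda)$-equivalent to a unit multiple of $f$.
\end{lemma}

\begin{proof}
Let $M:=\{w\in U^\perp\,|\,E(e,w)\in G\}$. This is a closed subgroup, hence a submodule. For each root $\delta$ of $E_6$, the affine root $\delta-e$ lies in $R$. So $M\supset E_6\otimes\Z_\ell\supset U'$ by \eqref{eq:tworefl}. Conjugating by $s_{\delta_0}$ shows that $E(f,w)\in G$ for $w\in M$.

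Put $\Lambda':=U\oplus M$. Let $G'\subset G$ be generated by the $E(e,w)$ and $E(f,w)$ with $w\in M$. Elements of $G'$ change any vector only by an element of $\Lambda'$.

First, if $(v,\Lambda')=\Z_\ell$, then we can move $v$ by $G'$ so that $(v,e)$ is a unit. Indeed,
$$(E(f,w)v,e)=(v,e)-(v,w)-Q(w)(v,f).$$
Suppose $(v,e)$ is not already a unit. If $(v,f)$ is not a unit either, take $w\in M$ with $(v,w)$ a unit. If $(v,f)$ is a unit, then one of $w=e'$, $f'$, $e'+f'$ works.

We claim that any $\delta\in R$ with $(\delta,\Lambda')=\Z_\ell$ lies in $\Lambda'$. We may move $\delta$ by $G'$, so assume that $(\delta,e)$ is a unit. Applying $E(e,w)$ for a suitable $w\in U'$, we get $(\delta,e')=1$. Applying $E(f,te')$ for a suitable $t$, we get in addition $(\delta,e)=0$. Now $E(e,e')\delta=\delta-e$ lies in $R$, so $E(e,\delta)\in G$ by \eqref{eq:tworefl}. Writing $\delta=w+ce$ with $w\in U^\perp$, we find $w\in M$. This proves the claim.

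So each $\delta\in R$ either lies in $\Lambda'$ or is orthogonal to $\Lambda'$ modulo $\ell$. In both cases $s_\delta$ preserves $\Lambda'+\ell\Lambda$. This module is therefore $G$-stable. It contains $\delta_0$, hence all of $R$. By Nakayama's lemma, $\Lambda'=\Lambda$ and $M=U^\perp$.

Finally, let $v$ be unimodular and isotropic. Move it by $G'$ so that $(v,e)$ is a unit, and then remove its $U^\perp$-component with some $E(e,w)$. The result is isotropic, so it is a unit multiple of $f$. Thus every $E(v,w)$ is $G'$-conjugate to an element of $G'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
We use the comparison with characteristic zero which is proved in Proposition \ref{prop:compare} below. It identifies $L_\ell$ with $H\otimes\Z_\ell$ for $\ell\neq p$, and $L_p$ with $W^\perp/W$. Here $W\subset H\otimes\Z_p$ is an isotropic summand of rank $p_g$, orthogonal to $h$ and fixed pointwise by $\Gamma$. Under these identifications $\mathcal G$ contains the diagonal image of $\Gamma$.

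Since $s_\delta$ fixes $W$ and $h$ for $\delta\in R$, the set $R$ lies in $(W\oplus\Z_ph)^\perp$. This lattice has corank $p_g+1$. By Proposition \ref{prop:top}(2), some elements of $R$ span a primitive sublattice of the same corank. So $R$ spans $(W\oplus\Z_ph)^\perp$, and its image spans $\Lambda_p$. In particular $\Lambda_p$ is even, and each $s_\delta$ is a reflection in every factor. By parts (1) and (3) of the proposition, Lemma \ref{lem:gen} applies to the closures of the images of $R$ and $\Gamma$. Hence the projection of $\mathcal G$ to $O(L_p)$ contains $E(\Lambda_p)$.

For $\ell\neq p$, the projection of $\mathcal G$ to $O(L_\ell)$ contains a conjugate of the full topological monodromy group, by Proposition \ref{prop:compare}(3). By Lefschetz theory, the set of all vanishing cycles is one orbit and spans $h^\perp\subset H$. So Lemma \ref{lem:gen} shows that this projection contains $E(\Lambda_\ell)$.

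It remains to separate the primes. For $w\in E_6$, the group $\Gamma$ contains $E(e,w)$ by \eqref{eq:tworefl}. As $\mathcal G$ is closed, it contains $E(e,w)$ for all $w\in E_6\otimes\widehat\Z$. So $\mathcal G_\ell:=\mathcal G\cap O(L_\ell)$ contains $E(e,w)$ for $w\in U'$. Moreover, $\mathcal G_\ell$ is normalized by $E(\Lambda_\ell)$.

For $w\in(U\oplus U')^\perp\subset\Lambda_\ell$, the transvection $E(e',w)$ fixes $e$ and sends $f'$ to $f'+w-Q(w)e'$. Conjugating $E(e,f')$ by it, we see that $E(e,w)\in\mathcal G_\ell$. Thus $\mathcal G_\ell$ contains all transvections based at $e$. By the last statement of Lemma \ref{lem:gen}, it contains $E(\Lambda_\ell)$.
\end{proof}

\section{The distribution of Brauer groups}\label{sec:dist}

Let $L$ be an even unimodular $\Z_\ell$-lattice. Let $N\subset L$ be zero, or be spanned by a primitive vector $h$ with $(h,h)\neq0$. Put $\nu:={\rm rk}\,N$ and $\Lambda:=N^\perp$. For $g\in O(L)$ fixing $N$ pointwise, define
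$$K_k(g):=\ker(g-1\,|\,L/\ell^k)\,/\,(N/\ell^k),$$
and define $r(g)\in\{0,1\}$ by $(-1)^{r(g)}=\det(-g\,|\,\Lambda)$. For $N=0$ this is the random kernel model of \cite{FLR}.

\begin{lemma}\label{lem:square}
There are an integer $j\equiv r(g)\bmod2$ and a symplectic $\ell$-group $T$ such that $K_k(g)\simeq(\Z/\ell^k)^j\oplus T[\ell^k]$ for all $k$.
\end{lemma}

\begin{proof}
Let $j$ be the rank of $\ker(g-1\,|\,\Lambda)$, and let $T$ be the torsion subgroup of $L/(g-1)L$. The isomorphism follows from the Smith normal form of $g-1$. The parity of $j$ follows from the classical identity $\det g=(-1)^{{\rm rk}(g-1)}$.

Put $I:=L\cap(g-1)L_\Q$, so that $T=I/(g-1)L$. For $x=(g-1)u\in I$ and $y\in I$, consider the Wall form $\langle x,y\rangle:=(u,y)\in\Q_\ell/\Z_\ell$. It does not depend on $u$, because $I^\perp=\ker(g-1)$. It descends to $T$, because $(u,(g-1)w)=-(g^{-1}x,w)$. It is alternating, because $(u,x)=-Q(x)$. If $(u,I)\subset\Z_\ell$, then $u\in L+I_\Q^\perp$ by unimodularity, and so $x\in(g-1)L$. Hence the form is nondegenerate.
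\end{proof}

Write $\Inj(A,K)$ for the set of injective homomorphisms $A\to K$.

\begin{lemma}\label{lem:moments}
Let $A=\bigoplus_{i=1}^s\Z/\ell^{k_i}$ with $k\geq k_1\geq\dots\geq k_s\geq1$, and suppose ${\rm rk}\,L\geq2s+7$. If $g$ is Haar random in a coset $g_0E(\Lambda)$, then the expected value of $|\Inj(A,K_k(g))|$ is $|\Sym^2A|$.
\end{lemma}

\begin{proof}
We use the following fact.

\smallskip
$(*)$ Given $u_1,\dots,u_t,w_0\in L$ with $t\leq s+2$, and $c\in\Z_\ell$, there is $w\in L$ with $Q(w)=c$ and $(w,u_j)=(w_0,u_j)$ for all $j$. Moreover $w$ pairs to $1$ with a vector orthogonal to all $u_j$. In particular, $w$ is not in their span modulo $\ell$.
\smallskip

Indeed, the orthogonal complement of the $u_j$ has a unimodular summand of rank at least ${\rm rk}\,L-2t\geq3$. So it contains a hyperbolic plane $\langle e'',f''\rangle$. Project $w_0$ away from this plane, and take $w=w_0+e''+(c-Q(w_0))f''$.

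In what follows, omit $h$ if $N=0$. Let $\Xi$ be the set of homomorphisms $A\to L/\ell^k$ which are injective modulo $N$. Each injection $A\to K_k(g)$ has $|A|^\nu$ lifts to $g$-fixed elements of $\Xi$. By Burnside's lemma for a coset, the expected number of fixed elements is the number of $E(\Lambda)$-orbits on $\Xi$ preserved by $g_0$.

An element of $\Xi$ is a tuple $v_i\in L/\ell^{k_i}$ such that $h,v_1,\dots,v_s$ are independent modulo $\ell$. It has the invariants
$$(v_i,h),\quad Q(v_i),\quad(v_i,v_j)\ \text{ for }j<i,\qquad\text{all modulo }\ell^{k_i},$$
which $g_0$ preserves. There are $|A|^\nu|\Sym^2A|$ possible values, and all occur by $(*)$. So it suffices to show that two tuples $v,v'$ with the same invariants lie in one orbit.

By Hensel's lemma, we can lift the vectors to $L$ one at a time so that the invariants agree exactly. Suppose $v_j=v_j'$ for $j<i$. We must move $v_i$ to $v_i'$ while fixing these $v_j$. By passing through a third vector given by $(*)$, we may assume that $h,v_1,\dots,v_i,v_i'$ are independent modulo $\ell$. Then $(*)$ gives an isotropic vector $e$, unimodular in $\Lambda$, with
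$$(e,v_j)=0\ \text{ for }j<i,\qquad(e,v_i)=(e,v_i')=1.$$
The transvection $E(e,v_i'-v_i)$ fixes $v_j$ for $j<i$ and sends $v_i$ to $v_i'$.
\end{proof}

These moments alone do not determine a distribution, but they do once the parity is fixed. This principle appears in \cite{EL}. We include a proof, by a method of Heath-Brown and Wood \cite{Wood}. For $r\in\{0,1\}$, let $\mathcal M_r$ be the set of isomorphism classes of finite $\Z/\ell^k$-modules of the form $(\Z/\ell^k)^r\oplus B\oplus B$.

\begin{lemma}\label{lem:unique}
At most one probability measure on $\mathcal M_r$ satisfies $\mathbb E|\Inj(A,K)|=|\Sym^2A|$ for all finite $\Z/\ell^k$-modules $A$.
\end{lemma}

\begin{proof}
Put $\lambda:=\ell^2$. Let $a_i$ and $b_i$ be the dimensions of $\ell^{i-1}A/\ell^iA$ and $\ell^{i-1}B/\ell^iB$. Then $|\Hom(A,K)|=|A|^r\lambda^{a\cdot b}$. Summing over quotients of $A$, we see that the hypothesis determines $\mathbb E\lambda^{a\cdot b}$ for all $a_1\geq\dots\geq a_k\geq0$. For $A=(\Z/\ell)^m$, the $q$-binomial theorem gives
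$$\mathbb E\lambda^{mb_1}\leq\mathbb E|\Hom(A,K)|=\prod_{i=1}^m(\ell^i+1)=O(\ell^{m(m+1)/2}).$$

Consider the entire function $F_j(z):=\prod_{i\geq0,\,i\neq j}(1-z/\lambda^i)=\sum c_mz^m$. Its coefficients satisfy $c_m=O(\ell^{-m(m-1)})$. Since $a\cdot b\leq(\sum a_i)b_1$, the series
$$\mathbb E\big[F_j(\lambda^{b_1})\lambda^{a\cdot b}\big]=\sum_mc_m\,\mathbb E\lambda^{mb_1+a\cdot b}$$
converges absolutely. Now $F_j(\lambda^{b_1})$ is nonzero exactly when $b_1=j$. So we know the integral of every $\lambda^{a\cdot b}$ over the finite set $\{b_1=j\}$. The characters $a\mapsto\lambda^{a\cdot b}$ are distinct, hence linearly independent. This determines the measure on that set.
\end{proof}

\begin{proposition}\label{prop:limit}
Take a sequence of cosets $g_0E(\Lambda)$ as above, with $r(g_0)=r$ and ${\rm rk}\,L\to\infty$. Then $K_k(g)$ converges in distribution to $(\Z/\ell^k)^r\oplus T[\ell^k]$, where $T$ has law $D_{\ell,r}$.
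\end{proposition}

\begin{proof}
Consider any sequence of measures on $\mathcal M_r$ for which $\mathbb E|\Inj(A,K)|\to|\Sym^2A|$ for all $A$. It is tight, because $\mathbb E|K|$ is bounded. The moments pass to any subsequential limit, because $|\Inj(A,K)|^2\leq|\Hom(A^2,K)|$ has bounded expectation. By Lemma \ref{lem:unique}, all such sequences have the same limit. By Lemmas \ref{lem:square} and \ref{lem:moments}, the $K_k(g)$ form such a sequence.

To identify the limit, take the kernel on $(\Z/\ell^k)^m$ of a Haar random alternating $m\times m$ matrix over $\Z_\ell$, with $m\equiv r\bmod2$. A given injection from $A$ lands in the kernel with probability $|A|^{-m}|\Sym^2A|$, as one sees in an adapted basis. So this is another such sequence. Almost surely the kernel is $(\Z/\ell^k)^r\oplus T_m[\ell^k]$, where $T_m$ is the torsion of the cokernel. By \cite[Thms.~1.6, 1.10]{BKLPR}, the law of $T_m$ tends to $D_{\ell,r}$.
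\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:avg}]
The open set $U^o$ is nonempty by Proposition \ref{prop:compare}, so its complement has density $O(1/q)$. Let $X\in U^o(\F_q)$. We have $H^1_{\rm fl}(\overline X,\mu_n)=\Pic(\overline X)[n]=0$. So the Hochschild--Serre spectral sequence gives
$$H^2_{\rm fl}(X,\mu_{\ell^k})=\ker(\Frob-1\,|\,L_\ell/\ell^k).$$
If $\ell$ is odd or $d$ is even, then $L_\ell$ is even, and we take $(L,N)=(L_\ell,\Z_\ell h)$. If $\ell=2$ and $d$ is odd, then $L_2=\Z_2h\oplus\Lambda_2$, and we take $(L,N)=(\Lambda_2,0)$. In both cases $\Sel_{\ell^k}(X)\simeq K_k(\Frob)$. Comparing \eqref{eq:sel} with Lemma \ref{lem:square} for large $k$, we see that $T_\ell(X)$ is symplectic.

By the Chebotarev density theorem \cite[Ch.~9]{KS}, the Frobenius elements modulo any fixed integer equidistribute in a coset of $\mathcal G$, with error $O(q^{-1/2})$. By Theorem \ref{thm:mono}, this coset is a union of cosets of $\prod E(\Lambda_\ell)$. On each of them, the components at different primes are independent.

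Now $|\Sel_n|=\sum_{m\mid n}|\Inj(\Z/m,\Sel_n)|$, and all our lattices have rank at least $19$. So Lemma \ref{lem:moments} with $s=1$ gives Corollary \ref{cor:avg}.

For the theorem, choose $k\geq2$ such that $\ell^{k-1}G_\ell=0$ for all $\ell\in\Sigma$. Since $T_\ell(X)$ is symplectic and $r\leq1$, the conditions $r_\ell(X)=r$ and $T_\ell(X)\simeq G_\ell$ are together equivalent to
$$\Sel_{\ell^k}(X)\simeq(\Z/\ell^k)^r\oplus G_\ell.$$
By Proposition \ref{prop:compare}(1), the parity $r(\Frob)$ is the same for all $\ell$. It takes each value on half of the coset of $\mathcal G$, because $\mathcal G$ contains a reflection. The ranks of the $L_\ell$ tend to infinity with $d$. Proposition \ref{prop:limit} holds for every sequence of cosets, so its convergence is uniform in the coset. The theorem follows.
\end{proof}

\section{Slope one cohomology}\label{sec:slope}

This section constructs $\cL_p$ and compares its monodromy with topology. It does not depend on Sections \ref{sec:big} and \ref{sec:dist}.

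\subsection*{The ordinary filtration}
Let $K/\Q_p$ be a finite extension, and let $\mathfrak X\subset\bP^3_{\cO_K}$ be a smooth surface with ordinary special fiber $X$. Frobenius is bijective on every $H^i(\overline X,\cO)$, so the sheaf $B\Omega^1=F_*\cO/\cO$ has no cohomology. The same holds for its Serre dual $B\Omega^2$. Thus $X$ is ordinary in the sense of Bloch and Kato.

Their theorem \cite[\S\S7, 9]{BK} gives a Galois equivariant spectral sequence
$$E_2^{s,t}=H^s(\overline X,W_k\Omega^t_{\log})(1-t)\Longrightarrow H^{s+t}(\mathfrak X_{\overline K},\mu_{p^k}),$$
and isomorphisms $H^s(\overline X,\Omega^t_{\log})\otimes\overline\F_p\simeq H^s(\overline X,\Omega^t)$. The terms of odd total degree vanish. So the sequence degenerates, and $E_2^{s,t}$ is free over $\Z/p^k$ of rank $h^{t,s}$. In the limit we get a filtration $F_0\subset F_1\subset F_2=H^2(\mathfrak X_{\overline K},\Z_p(1))$ by summands, with the following properties.
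\begin{enumerate}
\item[(a)] $F_0$ is the isomorphic image of $H^2(\overline X,\Z_p)(1)$, of rank $p_g$.
\item[(b)] $(F_1/F_0)/p^k\simeq H^1(\overline X,W_k\Omega^1_{\log})=H^2_{\rm fl}(\overline X,\mu_{p^k})$ as Galois modules.
\item[(c)] $F_1=F_0^\perp$, and $h\in F_1$.
\end{enumerate}
For (c), note that inertia acts on the graded pieces by $\chi,1,\chi^{-1}$, where $\chi$ is the cyclotomic character. It preserves the pairing and fixes $h$. So $F_1\subset F_0^\perp$ and $h\in F_1$, and the inclusion is an equality by rank.

\subsection*{The sheaf $\cL_p$}
Let $\pi$ be the universal surface over $\bA$, and put $\cR_k:=R^2\pi_*\Z/p^k$. On $\bA^o$, the Artin--Schreier sequence shows that $R^2\pi_*\Z/p$ is lisse of rank $p_g$, and that $R^1\pi_*\Z/p=R^3\pi_*\Z/p=0$. So $\cR_k|_{\bA^o}$ is lisse and free of rank $p_g$. This holds at singular surfaces too.

For a henselian pair, finite \'etale covers and sections of \'etale sheaves lift uniquely from the closed subscheme \cite[Tags 09ZS, 09ZH]{Stacks}. We apply this along the affine scheme $\bA^o$. We obtain a connected \'etale $V\to\bA$ with $V_{\F_p}=\bA^o$, a lisse sheaf $\cW_k$ on $V$, and a map
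$$\cW_k\to\cR_k|_V$$
which is an isomorphism on $\bA^o$. By uniqueness, these data are compatible as $k$ varies, after refining $V$.

At an $\cO_K$-point of $V\setminus\Delta$, this map is the one in (a). The scheme $V[1/p]\setminus\Delta$ is connected, and $\cR_k(1)$ is lisse on it. So there $\cW_k(1)$ is an isotropic subsheaf of $\cR_k(1)$, locally a summand, and orthogonal to $h$. Define
$$\cL_{p,k}:=\cW_k(1)^\perp/\cW_k(1)\qquad\text{on }V[1/p]\setminus\Delta.$$

\begin{lemma}\label{lem:extend}
The sheaf $\cL_{p,k}$ extends to a lisse sheaf on $V\setminus\Delta$. Its stalk at $X\in U^o(\F_q)$ is $H^2_{\rm fl}(\overline X,\mu_{p^k})$, as a Frobenius module.
\end{lemma}

\begin{proof}
We use the following criterion of Kerz and Schmidt \cite[Prop.~4.1]{KeS}. Let $Z$ be a regular, excellent, pure-dimensional scheme. A finite \'etale cover of a dense open $Z'\subset Z$ extends to one of $Z$ if, for every curve $C\subset Z$ meeting $Z'$, its pullback extends to an \'etale cover of the normalization of $C$.

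Take $Z=V\setminus\Delta$ and $Z'=Z[1/p]$. At a point above $p$, the completion of a normalized curve meeting $Z'$ is an $\cO_K$-point of $Z$. There the sheaf is $(F_1/F_0)/p^k$, which is unramified by (b). So the sheaf extends. To compute the stalk, lift $X$ to $W(\F_q)$ and apply (b) again.
\end{proof}

The pairing and the section $h$ extend as well, since $V$ is normal. We define $\cL_p$ to be the inverse system of the restrictions $\cL_{p,k}|_{U^o}$.

\subsection*{Specialization of local monodromy}
For $x\in\bA(\overline\F_p)$, let $S_x$ be the strict localization of $\bA$ at $x$. A subscript $0$ on a scheme over $\Z_{(p)}$ denotes its special fiber in this subsection. The divisor $\Delta_{\overline\F_p}$ is irreducible, and its general point is a surface whose only singularity is one ordinary double point. This holds for every $p$, including $p=2$ \cite[XVII]{SGA7}.

\begin{lemma}\label{lem:node}
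Let $s\in\Delta(\overline\F_p)$ be such a surface. There is a double cover $S'\to S_s$ with $S'$ strictly local, with $S'$ and $S'_0$ regular, and which is ramified over every point of $\Delta$.
\end{lemma}

\begin{proof}
Choose affine coordinates in which the equation of $s$ is $xy+z^2+(\text{higher terms})$. Let $F$ be the universal equation, and consider
$$\{F=F_x=F_y=0\}\subset\bA\times\bA^3.$$
This is an affine space, because we can solve for the coefficients of $1,x,y$. Let $S'$ be its strict localization at $(s,0)$. On the closed fiber of $S'\to S_s$, the equations $F_x=F_y=0$ force $x,y\in(z^2)$, so this fiber has length $2$. Thus $S'\to S_s$ is finite flat of degree $2$.

By properness, every singular point of a surface parametrized by $S_s$ lies on $S'$. The Jacobian determinant of $(F,F_x,F_y)$ with respect to $(x,y,z)$ vanishes at such a point. So the cover is ramified there.
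\end{proof}

\begin{proposition}\label{prop:spec}
Let $x\in\bA(\overline\F_p)$, and let $\mathcal F$ be a finite lisse sheaf on $S_x\setminus\Delta$. Suppose that inertia acts through a group of order at most $2$ at each generic point of $\Delta$. Then $\pi_1(S_{x,0}\setminus\Delta)$ and $\pi_1(S_x\setminus\Delta)$ have the same image in the automorphism group of a stalk of $\mathcal F$.
\end{proposition}

\begin{proof}
Let $Y$ be the normalization of $S_x$ in the connected Galois cover which trivializes $\mathcal F$. It suffices to show that $Y_0$ is irreducible. The scheme $Y$ is local, normal and excellent, so its completion is irreducible. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, the hypersurface $Y_0=\{p=0\}$ is connected in codimension one. So if it is reducible, then two of its components meet along a divisor.

Spread $Y$ out over an \'etale neighborhood of $x$, so that the hypothesis on inertia still holds and the two components remain distinct. Let $y$ be a general closed point of the divisor along which they meet, and let $s\in\bA(\overline\F_p)$ be its image. If $s\notin\Delta$, then $Y_0$ is smooth at $y$, which is absurd. So $s$ is a general point of $\Delta_{\overline\F_p}$.

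Pull the cover back to the scheme $S'$ of Lemma \ref{lem:node}. The generic points of $\Delta$ have characteristic zero, and $S'$ has ramification index $2$ over them. By Abhyankar's lemma, the pullback is unramified in codimension one. By purity, it is trivial. Hence $S'$ maps finitely onto the strict localization of $Y$ at $y$. Since $S'_0$ is irreducible, $Y_0$ has only one branch at $y$. This is a contradiction.
\end{proof}

By the Picard--Lefschetz formula, the hypothesis holds for $R^2\pi_*\mu_{\ell^k}$ with $\ell\neq p$. If $x$ is ordinary, then $S_x$ maps to $V$, and it holds for $\cL_{p,k}$ too.

\subsection*{Application}
Let $\cO$ be the strict henselization of $\Z_{(p)}$, embedded in $\C$. Let $\tilde x\in\bA(\cO)$ lift $x$, and let $\mathbb B\subset\bA(\C)$ be a small ball around $\tilde x$. A finite \'etale cover of $S_x\setminus\Delta$ is defined over an \'etale neighborhood of $x$. That neighborhood contains a distinguished lift of $\tilde x$, and so the cover restricts to the germ of $\mathbb B\setminus\Delta$. This gives a homomorphism
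\begin{equation}\label{eq:pi1}
\pi_1(\mathbb B\setminus\Delta)\to\pi_1(S_x\setminus\Delta),
\end{equation}
compatible with the comparison of \'etale and singular cohomology. We can now collect the facts used earlier.

\begin{proposition}\label{prop:compare}
The open set $U^o$ is nonempty, and the following hold.
\begin{enumerate}
\item For $X\in U^o(\F_q)$, the sign $\det(-\Frob\,|\,L_\ell)$ is the same for all $\ell$, including $\ell=p$.
\item For a suitable $X_0$ as in Section \ref{sec:planes}, there is an isotropic summand $W\subset H\otimes\Z_p$ of rank $p_g$, orthogonal to $h$ and fixed pointwise by $\Gamma$. The class $h$ is primitive in $W^\perp/W$. There are isometries
$$L_p\simeq W^\perp/W,\qquad L_\ell\simeq H\otimes\Z_\ell\quad(\ell\neq p)$$
preserving $h$, under which $\mathcal G$ contains the diagonal image of $\Gamma$.
\item For $\ell\neq p$, there is an isometry $L_\ell\simeq H\otimes\Z_\ell$ preserving $h$, under which the projection of $\mathcal G$ contains the image of $\pi_1(\bA(\C)\setminus\Delta)$.
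\end{enumerate}
\end{proposition}

\begin{proof}
Let $x$ be a union $X_x$ of $d$ planes over $\overline\F_p$, no four through a point. By Mayer--Vietoris, $H^2(X_x,\cO)$ is the second cohomology of the dual complex with coefficients in $\overline\F_p$, and Frobenius acts through the coefficients. So $x$ is ordinary, and $U^o$ is nonempty.

(1) Lift $X$ to a number field $F$ having a prime with residue field $\F_q$. The characters $\det H^2(X_{\overline F},\Q_\ell(1))$ of the Galois group of $F$ take values in $\{\pm1\}$. They are independent of $\ell$, by the Weil conjectures and the Chebotarev density theorem. Evaluate them on a lift of Frobenius at the chosen prime. For $\ell=p$, the pieces $F_0$ and $F_2/F_1$ are dual by (c), so their contributions to $\det(-\Frob)$ cancel.

(2) Lift the $d$ planes to $\cO$. Let $\mathfrak X_0$ be their union, and let $X_0$ be its complex fiber. The sheaves $\cW_k$ are constant on $S_x$. On $\mathbb B\setminus\Delta$ they give the image $W$ of
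$$H^2(X_x,\Z_p)=H^2(\mathfrak X_0,\Z_p)\to H^2(X_0,\Z_p)\to H\otimes\Z_p.$$
So $W$ is fixed pointwise by $\Gamma$. By the construction of $\cL_{p,k}$, it is an isotropic summand of rank $p_g$ orthogonal to $h$, and $\cL_p$ pulls back under \eqref{eq:pi1} to $W^\perp/W$. Now apply Proposition \ref{prop:spec} to finite direct sums of the sheaves $\cL_{p,k}$ and $R^2\pi_*\mu_{\ell^k}$. Since $S_{x,0}\setminus\Delta$ maps to $U^o_{\overline\F_p}$, the closed group $\mathcal G$ contains the image of $\Gamma$.

For primitivity, take a double line $\bP^1_\cO\subset\mathfrak X_0$. By Proposition \ref{prop:top}(2), its class lifts to some $c\in H$. Then $(h,c)=1$. Also $(W,c)=0$, because $H^2(\bP^1_\cO,\Z_p)=H^2(\bP^1_{\overline\F_p},\Z_p)=0$. So $h$ is primitive modulo $W$.

(3) Apply Proposition \ref{prop:spec} and \eqref{eq:pi1} at the origin of $\bA$. Since $\Delta$ is a cone, the local fundamental group at the origin is all of $\pi_1(\bA(\C)\setminus\Delta)$. Finally, $\pi_1(U^o_{\overline\F_p})$ surjects onto $\pi_1(\bA_{\overline\F_p}\setminus\Delta)$.
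\end{proof}

\end{document}
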